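# Online Multi-Level Aggregation Is O(log D)-Competitive

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized O(log D)-competitive algorithm for online multi-level aggregation on trees of depth D. It handles adversarial arrivals and general waiting costs, including deadlines. On every n-node tree we obtain the ratio O(log log n). The best previous bounds in these parameters were O(D) and O(log n), even for deadlines and with randomization allowed. The main idea is that each node guesses, on a geometric scale, how far ahead to serve, while its ancestors see only the distribution of that guess.

## 1. Introduction

### The problem

We are given a tree T with n nodes, root ρ and positive node weights w. Its depth D is the largest number of nodes on a root-to-leaf path.

A finite sequence of requests arrives over time. Request j arrives at node v_j at time a_j and reveals its waiting cost f_j : [a_j, ∞) → [0, ∞]. This function is nondecreasing and left-continuous, vanishes at a_j, and tends to infinity. Linear delay is f_j(t) = t − a_j. A deadline is a function that jumps from 0 to ∞.

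At any time t, after seeing the arrivals at t, the algorithm may perform a *service*. It buys a subtree containing ρ, pays its weight, and serves all pending requests in it. A request served at time t costs f_j(t). The goal is to serve all requests at minimum total cost. The offline optimum is denoted OPT.

Edge-weighted trees reduce to this model: move each weight to the lower endpoint of its edge and treat the subtrees of the root separately.

### Previous results

Bienkowski et al. [5] introduced the problem as a generalization of TCP acknowledgment and joint replenishment. The known upper bounds are as follows.

| Source | Waiting costs | Ratio |
|---|---|---|
| Bienkowski et al. [5] | general | O(D⁴2^D) |
| Buchbinder, Feldman, Naor, Talmon [6] | deadlines | O(D) |
| McMahan [11] | deadlines | D |
| Azar, Touitou [3] | general | O(D²) |
| Azar, Touitou [4] | general | O(log min{n, q}) |
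| Lin, Turoczy [7] | deadlines | O(χ) |
| Ahmadian, Chawla, Kumar, Purohit, Zhang [1] | general | 2D |

Here q is the number of requests and χ is the *caterpillar dimension* of T. This is the least number such that the nodes can be partitioned into downward paths, with every root-to-leaf path meeting at most χ of them. The heavy-path decomposition [12] gives χ ≤ min{D, 1 + log₂ n}.

The known lower bounds are constants: 4 for deterministic algorithms [5] and e for randomized ones [9].

Mari, Pawłowski, Ren and Sankowski [10] point to this gap as an open question. They obtain a constant ratio of expectations by assuming linear delay and Poisson arrivals with known rates. Lu, Ren and Liu [8] improved that constant. We address the worst-case gap itself.

### New results

Throughout, L = max{1, ⌈log₂ D⌉}. The adversary is oblivious.

**Theorem 1.** There is a randomized online algorithm whose expected cost on every input is at most (320L + 2)·OPT.

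**Theorem 2.** There is a randomized online algorithm with competitive ratio O(1 + log χ). In particular, the ratio is O(log log n) on every n-node tree.

These bounds improve the dependence on each of D, χ and n exponentially. To my knowledge, Theorem 1 is the first bound sublinear in the depth.

The results concern the competitive ratio. Each decision of the algorithm is a finite computation, but polynomial running time is not claimed. Whether a constant ratio is possible remains open.

### The idea

In the algorithms of [1, 3, 6], a node u that is bought spends about w(u) on the most urgent requests below it. Its next purchase is charged to this work. The same work can support a charge at every level, which loses a factor D.

Our node instead works at scale 2^k with probability roughly 2^(−k), for each of L scales. At the right scale, u is not bought again until the work has come due. No ancestor repeats that work, so u has an exclusive claim on it. If no scale is right, then so much work is available that all D levels can share it.

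The right scale depends on the future behavior of the ancestors of u. Guessing is useful only if they do not react to the guess. We therefore let every node decide from the *expected* state of its subtree, averaged over the random choices made below it.

Several ingredients have precedents. Counting disjoint intervals separately at each node comes from the offline 2-approximation for deadlines in [5]. The buffers of Section 2 are related to the saturation of edges in [2, 10]. Section 5 combines path decompositions, used for this problem in [7], with the usual doubling on a path.

## 2. From waiting costs to windows

Fix a nonempty input, so that OPT ≥ w(ρ). The preprocessing in Sections 2.1 and 2.2 is deterministic and online. It does not depend on the services performed.

### 2.1 Penalties

Number the requests 1, 2, … in order of arrival. Put ε_j = 2^(−j) w(ρ), and choose an integer K_j with K_j ε_j > w(T). For 1 ≤ ℓ ≤ K_j, give request j a *penalty* of mass ε_j with *due time*

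$$d_{j,\ell}=\max\{t\ge a_j: f_j(t)\le \ell\varepsilon_j\}.$$

Let F_j(t) be the mass of the penalties of j due strictly before t. We have f_j(t) > ℓε_j exactly when t > d_{j,ℓ}. Hence

$$F_j(t)\le f_j(t)\ \text{ for all } t,\qquad f_j(t)\le F_j(t)+\varepsilon_j\ \text{ for } t\le d_{j,K_j}. \tag{1}$$

### 2.2 Buffers and windows

Each node u has a buffer of capacity w(u). Penalty mass is divisible. At time t, do the following.

1. Put the penalties of each arriving request j into the buffer of v_j.
2. Process the nodes bottom-up. If the buffer of u is over capacity, keep the w(u) units that are due earliest and pass the rest to the parent. Mass that leaves the root is discarded.
3. Remove from the buffers all mass due at t. This mass *expires* at the node holding it.

Whenever a positive amount of a penalty with due time d leaves u in step 2 at time b, we *release* the *window* [b, d] at u. It is labelled by that penalty, and d is its *deadline*. There are finitely many windows.

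Let N(u) be the maximum number of pairwise disjoint windows of u. Let X be the total mass that expires, and put

$$\Gamma=\sum_u w(u)N(u).$$

**Lemma 3.** Γ ≤ X ≤ OPT.

*Proof.* Let [b, d] be a window of u. Just after its release, the buffer of u holds w(u) units, all due by d.

Consider the mass that has expired at u since this release, plus the mass in the buffer that is due by d. This sum stays at least w(u) through time d. Insertions and expirations do not decrease it. An overflow that removes mass due by d leaves the buffer full of mass due by d.

So at least w(u) units expire at u during [b, d]. Summing over disjoint windows and over nodes gives Γ ≤ X.

Now take any schedule and any piece of mass that expires. Say the piece belongs to request j and is due at d.

- If the schedule serves j after d, charge the piece to the waiting cost of j. By (1), that cost covers all such charges.
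- Otherwise j is served at some time τ ∈ [a_j, d]. After step 2 at time τ, the piece lies in the buffer of a node u on the path from v_j to ρ. The service buys u, and we charge the piece to this purchase.

A purchase of u receives at most w(u), the capacity of the buffer. Hence X ≤ OPT. ∎

### 2.3 Horizon schedules

A window is *open* from its release until it is closed by the rule below. Let e_u be the earliest deadline of an open window of u, or ∞ if there is none.

A *horizon schedule* performs a service at time t exactly when e_ρ = t, after the releases at t. In that service every node u has a *bid* g_u ∈ [−∞, ∞], and we require g_ρ > t. The service is determined top-down.

- The root is bought, with *horizon* H_ρ = g_ρ.
- Any other node u is bought exactly when its parent is bought and e_u < H_{par(u)}. Its horizon is then H_u = max{H_{par(u)}, g_u}.
- A purchase of u *closes* every open window of u with deadline strictly less than H_u.

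Every window of the root is closed by its deadline. Services occur at distinct times, and their number is at most the number of root windows. Windows of other nodes may stay open past their deadlines.

**Lemma 4.** A horizon schedule serves all requests, with total waiting cost at most 2·OPT.

*Proof.* Suppose a window of u, labelled by a penalty of j with due time d, is closed at time τ. We claim that j has been served by time τ.

This is clear if u = v_j. Otherwise, the child y of u toward v_j has a window with the same label, released no later. If that window is still open at τ, then e_y ≤ d < H_u, so the same service closes it. The claim follows by induction on the distance from v_j.

Consequently, if any part of a penalty leaves the root, its request is served by its due time. This happens for some penalty of each request j, because K_j ε_j > w(T). So j is served at a time τ_j ≤ d_{j,K_j}. Moreover, every penalty of j due before τ_j expires entirely in the buffers. By (1) and Lemma 3,

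$$\sum_j f_j(\tau_j)\le X+\sum_j\varepsilon_j\le 2\,\mathrm{OPT}.\qquad∎$$

Theorem 1 follows from Lemmas 3 and 4 and the next statement.

**Proposition 5.** Bids can be chosen online so that the expected total weight bought is at most 320LΓ.

## 3. The bidding algorithm

The words "ancestor" and "descendant" exclude the node itself. Within a service, the state of a node means its state just before the purchases.

### 3.1 Cycles and stages

The purchases of a node u are grouped into consecutive *cycles*. A cycle has *checkpoints*

$$s_0\le s_1\le\dots\le s_L\le s_{L+1}=\infty,$$

fixed when it opens. Its current *stage* is the least k ∈ {0, …, L} such that all horizons of u so far in the cycle are at most s_{k+1}.

If the current cycle opened at time t₀ and is in stage k, define

$$z_u=\min\Big(\{s_k\}\cup\{d:\ [b,d]\text{ is a window of }u\text{ released so far, with } b>t_0\}\Big).$$

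Both open and closed windows count here. Before the first purchase of u, put z_u = −∞.

The node is *ripe* at time t if z_u ≤ t. There are three kinds of purchase.

- An **opening** purchase is a purchase of a ripe node. It is the first purchase of a new cycle.
- A **rising** purchase is a purchase of an unripe node that increases its stage.
- All other purchases are **plain**.

A cycle contains one opening purchase and at most L rising purchases. The value z_u can increase only at an opening or rising purchase of u.

### 3.2 Bids

Each node u has an independent uniform random number ξ_{u,i} ∈ [0, 1] for each service number i. We call it a *coin*. During service i, write E_u for expectation conditioned on the coins of u and its ancestors from services 1, …, i − 1. Thus E_u averages over all coins of the descendants of u, **including their past coins**.

Bids are defined bottom-up. An unripe node bids −∞. A ripe node u first computes a *menu* of checkpoints and probabilities, and then draws its bid from the menu.

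**Keys.** For a descendant x of u, let (u, x] be the path from u to x with u removed. Define

$$\kappa_u(x)=\max\Big\{e_u,\ \max_{y\in(u,x]}\max\{e_y,g_y\}\Big\}.$$

For real s, put

$$A(s)=\{x:\ x\text{ is an unripe descendant of }u,\ \kappa_u(x)\le s\},\qquad G(s)=\mathbb E_u[w(A(s))].$$

**Checkpoints.** Set

$$s_0=\min\{s:G(s)\ge 8Lw(u)\},\qquad s_{k+1}=\min\{s:G(s)\ge 2G(s_k)\}\quad(0\le k<L).$$

The minimum of the empty set is ∞, and all checkpoints after an infinite one are infinite. By induction, every finite key, checkpoint and bid is the deadline of a released window. So G is a right-continuous step function with finitely many steps, and the minima exist. If s_k < ∞, then

$$s_k<s_{k+1}\qquad\text{and}\qquad G(s_k)\ge 2^k\cdot 8Lw(u). \tag{2}$$

**Options.** There is an *option* k for each k ∈ {0, …, L − 1} with s_k < ∞. Let R_k be the set of nodes in A(s_k) whose stage would increase if they were bought with horizon s_{k+1}. Put

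$$\alpha_k=\mathbb E_u[w(A(s_k)\setminus R_k)],\qquad \beta_k=\mathbb E_u[w(R_k)],\qquad p_k=\frac{4w(u)}{\alpha_k+\beta_k/L}.$$

Since α_k + β_k = G(s_k), inequality (2) gives p_k ≤ 2^(−k−1). Hence the p_k sum to less than 1.

**The draw.** Using ξ_{u,i}, the node takes option k with probability p_k and bids s_{k+1}. With the remaining probability it makes the *default* bid s₀.

If u is bought in this service, the checkpoints of the menu become those of its new cycle. Otherwise the menu is discarded.

### 3.3 Basic properties

**Lemma 6.**

(a) We always have z_u ≤ e_u.

(b) In a menu of u computed at time t, we have s₀ ≥ e_u and s₀ > t.

*Proof.* (a) This is trivial before the first purchase. Afterwards, let k be the current stage and consider an open window.

If it was released after the cycle opened, its deadline is at least z_u by definition. Otherwise it has survived every purchase of the cycle, so its deadline is at least the largest horizon of the cycle. That horizon is at least s_k. For k = 0 this holds because the opening bid is at least s₀. For k > 0 it follows from the minimality of k.

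(b) For every unripe descendant x, we have κ_u(x) ≥ e_u and κ_u(x) ≥ e_x ≥ z_x > t. ∎

At a service, z_ρ ≤ e_ρ = t. So the root is ripe and bids more than t, as a horizon schedule requires.

**Lemma 7 (locality).** Fix u and i.

(a) The coins of u and its ancestors before service i determine whether service i occurs, its time, and the state and menu of u in it. Adding the ancestors' coins for service i determines whether u is bought. Adding ξ_{u,i} determines its bid and horizon.

(b) Let Y be a function of the following data in service i: the state and menu of u, and the states and bids of its descendants. Conditioned on all coins of u and its ancestors, past and future, Y has expectation E_u[Y].

*Proof.* Part (a) follows by induction on i. The state of the root determines the next service time. The menu of u is computed from expectations conditioned on exactly the stated coins. The purchase rule for u involves only the states and bids on the path from ρ to u.

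For (b), apply (a) to u and its descendants. It shows that Y is a function of the coins on which E_u conditions and of the coins of the descendants of u. The remaining coins of u and its ancestors are independent of all these. ∎

The algorithm is online. The conditioning in E_u fixes the service times so far and the earlier purchases and horizons of u. To evaluate E_u, replay the descendants of u against these purchases and sum over their finitely many possible sequences of draws. This uses only windows already released.

Call a bought node u a *leader* if u = ρ or g_u ≥ H_{par(u)}. A leader is ripe, and its horizon is its bid. Every other bought node *follows* its nearest ancestor that is a leader, and has the same horizon.

A leader u satisfies e_u < g_u. A descendant x follows u exactly when e_y < g_u and g_y < g_u for all y ∈ (u, x]. Therefore

$$\text{the followers of a leader }u\text{ are the descendants }x\text{ with }\kappa_u(x)<g_u. \tag{3}$$

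## 4. Analysis

Give each cycle and each purchase of u the weight w(u). Let C be the expected total weight of all cycles. It is finite because the number of services is bounded. We show that the expected weight bought is at most 20LC, and that C ≤ 16Γ.

The *background* of a pair (u, i) consists of all coins of the ancestors of u, past and future, together with the coins of u before service i. By Lemma 7(a), the background determines:

- whether u opens a cycle in service i, and with which menu;
- if u ≠ ρ, the times and horizons of all purchases of its parent, including future ones.

The coin ξ_{u,i} is independent of the background.

### 4.1 Cost per cycle

**Lemma 8.** The expected total weight bought is at most 20LC.

*Proof.* Opening purchases have expected weight C, and rising purchases have expected weight at most LC. Every plain purchase is of an unripe node that follows a leader, and that leader is opening a cycle.

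Condition on a background in which u opens a cycle in service i. The background determines which bids would make u a leader. By (3), Lemma 7(b) and the minimality of the checkpoints, the expected weight of the unripe followers of u is

- at most 8Lw(u) under the default bid;
- at most 2G(s_k) = 2α_k + 2β_k under option k.

Let I be the set of options that make u a leader. Since p_k α_k ≤ 4w(u) and |I| ≤ L, the expected weight of the plain purchases that follow u is at most

$$8Lw(u)+\sum_{k\in I}p_k(2\alpha_k+2\beta_k)\le 16Lw(u)+2\sum_{k\in I}p_k\beta_k.$$

Under an option k ∈ I, every node of R_k follows u with a rising purchase. So the sum of p_k β_k over I is at most the expected weight of the rising purchases that follow u.

Each purchase follows at most one leader. Summing over (u, i), the plain purchases have expected weight at most 16LC + 2LC. The total is at most (19L + 1)C ≤ 20LC. ∎

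### 4.2 Three kinds of cycle

Let the cycles of u open at times t₁ < … < t_m.

- Cycle c is **external** if c ≥ m − 1, or if some window of u is contained in (t_c, t_{c+2}].
- Cycle c is **saturated** if it is not external and its final stage is L.
- A cycle opened in service i, at time t, is **promising** if its menu has an option k with the following property. If u took option k, with the background of (u, i) unchanged, then u would be a leader in service i and would not be bought at any time in (t, s_k).

Once the option is fixed, the time of the next purchase of u depends only on its windows and, if u ≠ ρ, on the purchases of its parent. So **the background determines whether a cycle is promising**. The option actually drawn plays no role.

**Lemma 9.** Suppose cycle c of u is not external, and let k be its final stage.

(a) Its checkpoint s_k is at most t_{c+1}.

(b) No purchase in cycle c closes a window of u released after t_c.

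*Proof.* No window of u lies in (t_c, t_{c+2}]. So u can be ripe at t_{c+1} only because s_k ≤ t_{c+1}. This proves (a).

For the same reason, some checkpoint of cycle c + 1 is at most t_{c+2}. By Lemma 6(b), e_u ≤ t_{c+2} just before the purchase at t_{c+1}. Thus a window J with deadline at most t_{c+2} is open at that moment.

Since J does not lie in (t_c, t_{c+2}], it was released by time t_c. It therefore survived all purchases of cycle c, so all horizons of that cycle are at most t_{c+2}. A window released after t_c and closed in cycle c would then lie in (t_c, t_{c+2}]. This proves (b). ∎

**Lemma 10.** Every cycle is external, saturated or promising.

*Proof.* Let cycle c of u be neither external nor saturated. Its final stage k is less than L, and s_k ≤ t_{c+1} < ∞ by Lemma 9(a). So option k exists. We compare the actual run with a modified run in which u takes option k at time t_c.

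All actual horizons of u in the cycle are at most s_{k+1}. If u has a parent, the parent's horizon at t_c is therefore at most s_{k+1}. So u is a leader in the modified run.

Suppose u is bought in the modified run at a time τ ∈ (t_c, s_k). Then some window [b, d] of u is open at τ in that run, and one of the following holds:

- u = ρ and d = τ;
- the parent of u is bought at τ with horizon greater than d.

The same condition holds in the actual run, because the purchases of the parent do not depend on the coins of u. So the actual run closes this window by time τ, and τ < t_{c+1}. Lemma 9(b) then gives b ≤ t_c.

The two runs agree before the service at t_c, so the window is open at the start of that service in both. It survives the horizon s_{k+1} in the modified run, so d ≥ s_{k+1}. To close it, the actual run must use a horizon greater than s_{k+1} during cycle c. This is a contradiction, so the cycle is promising. ∎

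Write C_ext, C_sat and C_prom for the expected total weights of the three kinds of cycle.

### 4.3 Counting cycles

**Lemma 11.** C_ext ≤ 4Γ.

*Proof.* The intervals (t_c, t_{c+2}] with c odd are pairwise disjoint, and so are those with c even. Hence u has at most 2N(u) + 2 external cycles. If u has any cycle, then it has a window, so 2N(u) + 2 ≤ 4N(u). ∎

**Lemma 12.** C_sat ≤ C/4.

*Proof.* For a saturated cycle c of u, Lemma 9(a) gives s_L ≤ t_{c+1} < ∞. Let B_{u,c} be the realized set A(s_L) in the service that opens this cycle.

The coins of u and its ancestors determine whether u opens a saturated cycle in a given service. So Lemma 7(b) and (2) give

$$\mathbb E\sum_{(u,c)\text{ saturated}}w(B_{u,c})\ \ge\ 8L\,2^L\,C_{\rm sat}. \tag{4}$$

Let x ∈ B_{u,c}. Since x is unripe at t_c, it has been bought before. Assign the triple (u, c, x) to the last opening or rising purchase of x before time t_c.

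Just before the service at t_c, we have

$$z_x\le e_x\le s_L\le t_{c+1}.$$

The value z_x cannot increase until the next opening or rising purchase of x. If x also belongs to B_{u,c′} for some c′ > c, then x is unripe at t_{c′}, so such a purchase has occurred in [t_c, t_{c′}). Thus, for fixed u and x, distinct cycles are assigned to distinct purchases.

Each node x has at most D ancestors. Opening and rising purchases have expected total weight at most (L + 1)C. So the left side of (4) is at most D(L + 1)C. The lemma follows from D ≤ 2^L and L + 1 ≤ 2L. ∎

**Lemma 13.** C_prom ≤ C/2.

*Proof.* Give a purchase of x the *value*

- w(x)/L if it is rising;
- w(x) if it is plain and is the last purchase of its cycle;
- 0 otherwise.

A cycle of x contains value at most 2w(x). So the expected total value is at most 2C.

Condition on a background in which u opens a promising cycle in service i, at time t. Let k be the least option witnessing this. With probability p_k, node u takes option k. Suppose it does.

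Then u is a leader with horizon s_{k+1} > s_k. By (3), every x ∈ A(s_k) follows u. If x ∈ R_k, its purchase is rising and has value w(x)/L.

If x ∈ A(s_k) \ R_k, its purchase is plain. Before this purchase we have z_x ≤ e_x ≤ s_k, and a plain purchase does not change z_x. Node u is not bought in (t, s_k), so neither is x. Hence x is ripe at its next purchase, if there is one. The present purchase is therefore the last of its cycle and has value w(x).

By Lemma 7(b), the expected value of the purchases that follow u in this service, given the background, is at least

$$p_k\,(\alpha_k+\beta_k/L)=4w(u).$$

Each purchase follows at most one leader. Summing over (u, i) gives 4C_prom ≤ 2C. ∎

**Proof of Proposition 5 and Theorem 1.** By Lemmas 10–13,

$$C\le 4\Gamma+C/4+C/2.$$

Since C is finite, C ≤ 16Γ. By Lemma 8, the expected weight bought is at most 320LΓ, which proves Proposition 5. By Lemmas 3 and 4, the expected total cost is at most (320L + 2)·OPT. ∎

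## 5. Proof of Theorem 2

Fix a partition of T into downward paths such that every root-to-leaf path meets at most χ of them. We build a weighted forest T′ of depth at most χ that approximates all service costs within a factor 4.

**The forest.** For a node v on a path P of the partition, let W(v) be the weight of the part of P from its top node to v, inclusive. Put

$$\varphi(v)=\big(P,\lceil\log_2W(v)\rceil\big).$$

The nodes of T′ are the pairs φ(v), and the node (P, r) has weight 2^r. If P contains ρ, every node (P, r) is a root. Otherwise, the parent of every node (P, r) is φ(y), where y is the parent in T of the top node of P. The depth of T′ is at most χ.

**Comparing costs.** For a set S of nodes of T, let cost(S) be the weight of the union of their root paths in T. Let cost′(S) be the same quantity for φ(S) in T′. We claim that

$$\operatorname{cost}(S)\le\operatorname{cost}'(S)\le4\operatorname{cost}(S). \tag{5}$$

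The root path of φ(x) contains one node for each path P met by the root path of x. That node is φ(y), where y is the deepest node of P on the root path of x.

Consider a path P met by the root paths of S, and let v be the deepest node of P on any of them. Then P contributes W(v) to cost(S). Its contribution to cost′(S) is a sum of distinct powers of two, the largest of which is 2^⌈log₂ W(v)⌉. This sum lies between W(v) and 4W(v). Other paths contribute nothing to either cost. This proves (5).

**The simulation.** Move each request j to φ(v_j), and run the algorithm of Theorem 1 on each component of T′. Whenever it serves a set of requests, buy the union of their root paths in T.

By (5), this costs no more than the simulated service. Every request is served no later than in the simulation. Also by (5), the sum of the optima of the components of T′ is at most 4·OPT. The competitive ratio is therefore at most

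$$4\big(320\max\{1,\lceil\log_2\chi\rceil\}+2\big).$$

Finally, χ ≤ 1 + log₂ n gives the bound O(log log n). ∎

## 6. Open problems

The randomized competitive ratio now lies between a constant and O(min{log D, log log n}). Three questions remain.

1. Is the ratio bounded by a constant?
2. Can a deterministic algorithm achieve o(D)? Lemmas 10 and 13 rely on the input and the ancestors of a node being independent of its draw.
3. Can O(log D) be achieved in polynomial time? The obstacle here is evaluating the conditional expectations E_u.
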